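\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\Pr}{{\rm Pr}}
\newcommand{\E}{{\rm E}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\xc}{{\rm xc}}
\newcommand{\sxc}{{\rm sxc}}
\newcommand{\STAB}{{\rm STAB}}
\newcommand{\I}{{\cal I}}
\newcommand{\W}{{\cal W}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\done}{\hfill$\square$\medskip}

\title{Extended formulations of stable set polytopes of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of the smallest linear or semidefinite program that describes the stable set polytope of a random graph $G$ in $G(n,p)$, where the program may depend on $G$ in any way. For $d_0/n\le p\le 1/2$, with $d_0$ an absolute constant, we show that both sizes are asymptotically almost surely $\exp(\Theta(\log^2(np)/p))$. This closes the gap left by Braun, Fiorini and Pokutta, and gives $n^{\Theta(\log n)}$ for almost all graphs. We also prove matching bounds for approximate formulations. For almost all graphs, the best ratio achievable in polynomial size has order $\sqrt{\log n}$.
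\end{abstract}

\section{Introduction}
For a graph $G=(V,E)$, the {\it stable set polytope} $\STAB(G)$ is the convex hull of the incidence vectors of the stable (independent) sets of $G$. A {\it semidefinite formulation} of size $r$ of a convex set $Q$ expresses $Q$ as an affine image of an affine section of the cone of $r\times r$ positive semidefinite matrices. A {\it linear formulation} uses the orthant $\mathbb R_+^r$ instead, and is the special case of diagonal matrices. Let $\xc(G)$ and $\sxc(G)$ be the least sizes of a linear and of a semidefinite formulation of $\STAB(G)$. One variable for each stable set always suffices, so
\begin{equation}\label{eq:trivial}
\sxc(G)\le \xc(G)\le i(G),
\end{equation}
where $i(G)$ is the number of stable sets.

The systematic study of such formulations goes back to Yannakakis \cite{yan}. Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{fmptw} constructed graphs on $n$ vertices with $\xc(G)\ge 2^{\Omega(\sqrt n)}$, and G\"o\"os, Jain and Watson \cite{gjw} raised this to $2^{\Omega(n/\log n)}$. Lee, Raghavendra and Steurer \cite{lrs} gave the first superpolynomial bounds for $\sxc$. Exponential semidefinite bounds were proved very recently for the matching polytope \cite{oai} and for constraint satisfaction problems \cite{kl}.

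Braun, Fiorini and Pokutta \cite{bfp} raised the problem of estimating $\xc(G)$ for $G\in G(n,p)$. They proved superpolynomial lower bounds from $p=\Omega(\log^{6+\epsilon}n/n)$ to $p=o(1/\log n)$, and left open an essentially quadratic gap between the exponents of their lower and upper bounds. For example, when $p=n^{-\epsilon}$ with $\epsilon<1/4$, their lower bound is $2^{\Omega(\sqrt{n^{\epsilon}\log n})}$, while (\ref{eq:trivial}) gives $2^{O(n^\epsilon\log^2n)}$.

Their method is to find a prescribed hard graph as an induced subgraph of $G$. For $p=1/2$ this cannot succeed, however strong the worst-case bounds become. A prescribed graph that is likely to appear has at most $2\log_2n+2$ vertices, and hence $O(n^2)$ stable sets. To our knowledge, no superpolynomial lower bound was known for constant $p$, even for linear formulations.

Our results also cover approximations. For $K\ge1$, let $\xc_K(G)$ and $\sxc_K(G)$ be the least sizes of a linear and of a semidefinite formulation of some set $Q$ with
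\[
\STAB(G)\subseteq Q\subseteq K\cdot\STAB(G).
\]
Optimizing over $Q$ estimates the maximum weight of a stable set within a factor $K$, for all nonnegative vertex weights.

\begin{theorem}\label{t:half}
Asymptotically almost surely, a graph $G\in G(n,1/2)$ has
\[
\xc(G)=n^{\Theta(\log n)}\qquad\mbox{and}\qquad \sxc(G)=n^{\Theta(\log n)}.
\]
Moreover, both $\xc_K(G)$ and $\sxc_K(G)$ are $n^{\Theta(1+K^{-2}\log n)}$, uniformly for $K\ge1$.
\end{theorem}

Thus polynomial size is possible exactly when $K=\Omega(\sqrt{\log n})$. We deduce Theorem \ref{t:half} from a statement that reaches down to constant average degree.

\begin{theorem}\label{t:main}
There are positive absolute constants $c$, $C$ and $d_0$ with the following property. Let $d_0/n\le p\le 1/2$ and $d=np$. Asymptotically almost surely, $G\in G(n,p)$ satisfies
\[
c\left(\log n+\frac{\log^2d}{pK^2}\right)\le\log\sxc_K(G)\le\log\xc_K(G)\le C\left(\log n+\frac{\log^2d}{pK^2}\right)
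\]
for all $K$ with $1\le K\le 10^{-5}\log d/\log\log d$. In particular, $\xc(G)$ and $\sxc(G)$ are both $\exp(\Theta(p^{-1}\log^2d))$.
\end{theorem}

In this whole range of $p$, the trivial bound (\ref{eq:trivial}) is therefore optimal up to a fixed power. Lower bounds for relaxations that are fixed before the graph is drawn, such as the sum-of-squares bound in \cite{bhk}, concern a different question. Our formulations may contain the inequality $\sum_vx_v\le\alpha(G)$, where $\alpha(G)$ is the independence number, so they certify $\alpha(G)$ at no cost.

The proof of the lower bound resembles an argument of Chung and Peng \cite{cp}. They showed that partitioning the edges of a random graph into stars is nearly the best way to partition them into complete bipartite graphs. They record each piece by its smaller side alone, and they split the pieces at a threshold for the size of that side. The pieces above the threshold cover few edges, because a fixed large set seldom lies in a random neighborhood. The pieces below the threshold are shown to miss more edges than that.

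Our problem has the same shape. A linear formulation is a decomposition of a slack matrix into weighted complete bipartite graphs \cite{yan}, and (\ref{eq:trivial}) is the decomposition into stars. The two halves of the threshold argument have analogues in Lemmas \ref{l:large} and \ref{l:small}. The estimates of \cite{cp} do not themselves apply, because the pieces of a formulation do not come with a side consisting of vertices of $G$. Lemma \ref{l:expand} supplies one.

Several ideas are borrowed. The reduction of small formulations to functions of low degree originates in \cite{clrs,lrs}. Testing a well spread family against a sparse random set is familiar from monotone circuit bounds \cite{hr}. The closest result to Lemma \ref{l:expand} that we know is the smoothing theorem of \cite{oai}, which also builds matrix square roots one coordinate at a time while controlling a weighted Gram matrix. There the representation depends on a restriction made of independent choices. Random stable sets lack this independence, so we need one expansion that serves all of them, with no loss in the number of coordinates.

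Section \ref{s:pre} collects notation and facts on random graphs. Section \ref{s:pieces} expands a positive semidefinite function into pieces, and Section \ref{s:sides} estimates the pieces with large and with small sides. Section \ref{s:crit} combines these estimates into a lower bound for general set systems. Section \ref{s:lp} constructs the linear program for the upper bound. The two theorems are proved in Section \ref{s:proof}, and Section \ref{s:open} lists some questions.

\section{Preliminaries}\label{s:pre}
Logarithms are natural unless a base is shown. For $x\in\mathbb R^V$ and $W\subseteq V$, put $x(W)=\sum_{v\in W}x_v$. For $w\in\mathbb R_+^V$, let $\alpha_w$ be the maximum of $w(I)$ over the stable sets $I$. We write $G[W]$ for the subgraph induced by $W$ and $e(W)$ for its number of edges. A {\it $\rho$-random} subset of $V$ contains each element independently with probability $\rho$.

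Matrices are real, and psd means symmetric and positive semidefinite. We write $X\preceq Y$ if $Y-X$ is psd. The operator norm is $\|\cdot\|$ and the Frobenius norm is $\|\cdot\|_F$. We use the bound $\sum_{i\le t}\binom ni\le(en/t)^t$ for $0<t\le n$, together with the inequalities of Chernoff and of L\"owner and Heinz.

\begin{theorem}[see \cite{jlr}]\label{t:chernoff}
Let $X$ be a binomial random variable with $\E X\le\mu$. Then $\Pr(|X-\E X|\ge\xi\mu)\le2e^{-\xi^2\mu/3}$ for $0<\xi\le1$, and $\Pr(X\ge s)\le(e\mu/s)^s$ for $s\ge\mu$.
\end{theorem}

\begin{theorem}[see \cite{bhatia}]\label{t:lh}
If $0\preceq X\preceq Y$ and $0<s\le1$, then $X^s\preceq Y^s$.
\end{theorem}

The next lemma is a standard form of the factorization theorem \cite{yan,gpt}.

\begin{lemma}\label{l:fact}
Suppose $Q$ has a semidefinite formulation of size $r$. Then there are psd matrices $A_x$ and $B_f$ of order at most $r+1$ such that $f(x)=\tr(A_xB_f)$ for all $x\in Q$ and all affine functions $f$ that are nonnegative on $Q$.
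\end{lemma}

\pf Let $Q$ be the image under an affine map $\pi$ of the psd matrices in an affine space ${\cal A}$. The range of such a matrix of maximum rank contains the ranges of all the others. Restricting to it, we may assume that ${\cal A}$ contains a positive definite matrix. Strong duality then gives a psd matrix $B$ and a number $\mu\ge0$ with $f(\pi(X))=\tr(XB)+\mu$ on ${\cal A}$. Take $B_f=B\oplus\mu$ and $A_x=X\oplus1$, where $X$ is a psd preimage of $x$ in ${\cal A}$. \done

Whenever $G\in G(n,p)$, we assume that $d_0/n\le p\le1/2$ with $d_0$ sufficiently large, and we put
\[
d=np,\qquad L=\log d,\qquad \kappa=L/p.
\]

\begin{lemma}\label{l:count}
Asymptotically almost surely, for every integer $a\ge(\log L)/p$, the graph $G$ has at most $(de^{-pa/2})^a$ stable sets of size $a$. Consequently $\alpha(G)\le2\kappa$ and $i(G)\le d^{2\kappa}$.
\end{lemma}

\pf Since $pa\ge\log L\ge7$, the expected number of these sets is
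\[
\binom na(1-p)^{\binom a2}\le\left(\frac{e^{5/4}}{pa}\,de^{-pa/2}\right)^a\le2^{-a}(de^{-pa/2})^a.
\]
As $(\log L)/p\to\infty$, the first assertion follows from Markov's inequality and a sum over $a$. For $a>2\kappa$ the bound is less than one. Hence $\alpha(G)\le2\kappa$ and $i(G)\le(en/2\kappa)^{2\kappa}\le d^{2\kappa}$. \done

\begin{lemma}\label{l:spread}
Let $k=\lfloor\kappa/10\rfloor$. Asymptotically almost surely, $G$ has stable sets of size $k$, and a uniformly chosen one $I$ satisfies
\[
\Pr(S\subseteq I)\le\left(\frac{Le^{2p|S|}}{d}\right)^{|S|}
\]
for all $S\subseteq V$ with $1/p\le|S|\le k$.
\end{lemma}

\pf Put $\xi=d^{-1/4}$ and $n_t=n(1-p)^t$. For $t\le k$ we have $n_t\ge ne^{-2pt}\ge nd^{-1/5}$. Fix a set $T$ of size $t\le k$. The number of vertices outside $T$ with no neighbor in $T$ is binomial with mean $(1-t/n)n_t$, and $t/n\le\xi/2$. By Theorem \ref{t:chernoff}, it lies between $(1-\xi)n_t$ and $(1+\xi)n_t$ except with probability at most $2\exp(-nd^{-7/10}/12)$. There are at most $d^{\kappa/10}=\exp(nL^2/10d)$ choices for $T$. So asymptotically almost surely these bounds hold for every $T$.

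Now choose vertices one at a time. There are at least $\frac1{k!}\prod_{0\le t<k}(1-\xi)n_t$ stable sets of size $k$. At most $\frac1{(k-s)!}\prod_{s\le t<k}(1+\xi)n_t$ of them contain a given set $S$ of size $s$. The ratio is at most $e^{3\xi k}(k/n_s)^s$. To finish, note that $3\xi k\le1/p\le s$ and $ek/n_s\le Le^{2ps}/d$. \done

The last lemma of this section is needed only for the upper bound.

\begin{lemma}\label{l:density}
Asymptotically almost surely, every nonempty $W\subseteq V$ has the following properties.
\begin{description}
\item[(a)] $G[W]$ has a vertex of degree at most $8p|W|+4L$.
\item[(b)] If $|W|\ge100\kappa b$ with $b\ge1$, then $\alpha(G[W])\ge(\log b)/4p$.
\end{description}
\end{lemma}

\pf Let $t=|W|$ and $y=pt$. Theorem \ref{t:chernoff} gives
\[
\Pr\bigl(e(W)\ge(4y+2L)t\bigr)\le\beta^{2Lt},\qquad\mbox{where } \beta=\frac{ey}{8y+4L}\le\min\{y,1/e\}.
\]
Here $\beta^{2L}\le e^2y\min\{y,1\}/d^2$, and there are at most $(ed/y)^t$ sets of size $t$. Thus (a) fails with probability at most
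\[
\sum_{t\ge1}\left(e^3\min\{t/n,1/d\}\right)^t\le\sum_{t\ge1}\frac{e^3t}{n}\,2^{1-t}=o(1).
\]

For $t\ge100\kappa$ we have $\Pr(e(W)\ge\frac34pt^2)\le2e^{-pt^2/24}\le2d^{-4t}$, and there are at most $d^t$ sets of size $t$. So we may assume that each such set induces a graph with a vertex of degree at most $1.5pt$. Deleting this vertex and its neighbors leaves at least $(1-1.6p)t\ge e^{-4p}t$ vertices. Starting from at least $100\kappa b$ vertices, we can do this at least $(\log b)/4p$ times. The chosen vertices form a stable set, which proves (b). \done

\section{Pieces with a given side}\label{s:pieces}
Throughout Sections \ref{s:pieces}--\ref{s:crit}, we fix numbers
\[
0<\rho<1,\qquad 1<q\le2,\qquad \theta=(q-1)\rho/4,
\]
and $U$ is a $\rho$-random subset of a finite set $V$. We begin with an inequality that handles one element of $V$.

\begin{lemma}\label{l:step}
Let $X_0$ and $X_1$ be psd matrices of the same order. Put $X=(1-\rho)X_0+\rho X_1$ and $R=X_1^{1/2}-X^{1/2}$. Then
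\[
\tr\bigl((X+\theta R^2)^q\bigr)\le(1-\rho)\,\tr(X_0^q)+\rho\,\tr(X_1^q).
\]
\end{lemma}

\pf We first prove a strengthened form of Klein's inequality. For all psd matrices $Y$ and $Z$,
\begin{equation}\label{eq:klein}
\tr\bigl(Y^q-Z^q-qZ^{q-1}(Y-Z)\bigr)\ge(q-1)\,\tr\bigl(Z^{q-1}(Y^{1/2}-Z^{1/2})^2\bigr)\ge0.
\end{equation}
After the square is expanded, every term has the form
\[
\tr\bigl(f(Z)g(Y)\bigr)=\sum_{i,j}f(z_i)g(y_j)\langle u_i,v_j\rangle^2,
\]
where $(u_i)$ and $(v_j)$ are orthonormal eigenbases of $Z$ and $Y$, with eigenvalues $z_i$ and $y_j$. So it suffices to prove (\ref{eq:klein}) for numbers. By homogeneity and continuity, we may take $Z=1$ and $Y=s^2$ with $s>0$. Since $\log s\ge1-1/s$, we have
\[
s^{2q}\ge s^2\bigl(1+2(q-1)\log s\bigr)\ge s^2+2(q-1)(s^2-s).
\]
Hence $s^{2q}-1-q(s^2-1)\ge(q-1)(s-1)^2$, and (\ref{eq:klein}) follows.

Apply (\ref{eq:klein}) with $Z=X$ to $Y=X_0$ and $Y=X_1$, and average with weights $1-\rho$ and $\rho$. The linear terms cancel, leaving
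\begin{equation}\label{eq:gain}
(1-\rho)\,\tr(X_0^q)+\rho\,\tr(X_1^q)-\tr(X^q)\ge4\theta\,\tr(X^{q-1}R^2).
\end{equation}
Next let $Z=X+\theta R^2$. Since $R^2\preceq2X_1+2X\preceq(4/\rho)X$, we have $Z\preceq2X$. Theorem \ref{t:lh} gives $Z^{q-1}\preceq2X^{q-1}$. Now (\ref{eq:klein}) with $Y=X$ yields
\[
\tr(Z^q)-\tr(X^q)\le q\theta\,\tr(Z^{q-1}R^2)\le4\theta\,\tr(X^{q-1}R^2).
\]
Comparing this with (\ref{eq:gain}) proves the lemma. \done

\begin{lemma}\label{l:expand}
Let $B(W)$ be a psd matrix of order $r$ for each $W\subseteq V$. There are matrices $\Psi_S$, for $S\subseteq V$, with $r$ rows and a common number of columns, such that the sums $\Psi(T)=\sum_{S\subseteq T}\Psi_S$ satisfy
\begin{equation}\label{eq:square}
\E\,B(U\cup T)=\Psi(T)\Psi(T)^{\top}\qquad\mbox{for all }T\subseteq V,
\end{equation}
and
\begin{equation}\label{eq:mass}
\sum_{S\subseteq V}\theta^{q|S|}\|\Psi_S\|^{2q}\le\E\,\tr\bigl(B(U)^q\bigr).
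\end{equation}
\end{lemma}

We call $\Psi_S$ the {\it piece with side $S$}. It contributes to $\Psi(T)$ exactly when $T$ contains $S$, just as a complete bipartite graph with side $S$ can reach a vertex only when the neighborhood of that vertex contains $S$.

\medskip
\pf Write $Y_S=\theta^{|S|}\Psi_S^{\top}\Psi_S$ and $Y=\sum_SY_S$. By Theorem \ref{t:lh},
\[
\tr(Y^q)=\sum_S\tr(Y^{q-1}Y_S)\ge\sum_S\tr(Y_S^q)\ge\sum_S\theta^{q|S|}\|\Psi_S\|^{2q}.
\]
It is therefore enough to obtain (\ref{eq:square}) together with
\begin{equation}\label{eq:gram}
\tr(Y^q)\le\E\,\tr\bigl(B(U)^q\bigr).
\end{equation}
We use induction on $|V|$, for all $r$ at once. If $V$ is empty, take $\Psi_\emptyset=B(\emptyset)^{1/2}$.

Otherwise choose $v\in V$, and put $V'=V\setminus\{v\}$ and $U'=U\cap V'$. For $W\subseteq V'$, let $X(W)$ and $R(W)$ be the matrices of Lemma \ref{l:step} for $X_0=B(W)$ and $X_1=B(W\cup\{v\})$. Define
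\[
N(W)=\begin{pmatrix}X(W)^{1/2}\\ \sqrt\theta\,R(W)\end{pmatrix},\qquad B'(W)=N(W)N(W)^{\top}.
\]
The matrix $B'(W)$ has order $2r$. Its nonzero eigenvalues are those of $N(W)^{\top}N(W)=X(W)+\theta R(W)^2$. Hence Lemma \ref{l:step} gives
\[
\E\,\tr\bigl(B'(U')^q\bigr)\le\E\,\tr\bigl(B(U)^q\bigr).
\]
Apply the induction hypothesis to $B'$, and split the resulting pieces into two blocks of $r$ rows:
\[
\Psi'_S=\begin{pmatrix}\Psi_S\\ \sqrt\theta\,\Psi_{S\cup\{v\}}\end{pmatrix}\qquad(S\subseteq V').
\]
This defines a piece for every subset of $V$. The matrix $Y$ is the same for the two families of pieces, so (\ref{eq:gram}) holds.

To check (\ref{eq:square}), consider the $r\times2r$ matrices $P_0=({\rm Id},\,0)$ and $P_1=({\rm Id},\,\theta^{-1/2}{\rm Id})$. For $W,T\subseteq V'$ we have
\begin{align*}
P_0B'(W)P_0^{\top}&=X(W), & P_0\Psi'(T)&=\Psi(T),\\
P_1B'(W)P_1^{\top}&=B(W\cup\{v\}), & P_1\Psi'(T)&=\Psi(T\cup\{v\}).
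\end{align*}
Multiply the identity $\E\,B'(U'\cup T)=\Psi'(T)\Psi'(T)^{\top}$ by $P_i$ on the left and by $P_i^{\top}$ on the right. For $i=0$ this gives (\ref{eq:square}) for $T$, and for $i=1$ it gives (\ref{eq:square}) for $T\cup\{v\}$. \done

\section{Bounding large and small sides}\label{s:sides}
Fix integers $D\ge1$ and $k\ge2D$, and put
\[
M=(ek/D)^{2D}.
\]
A side is {\it small} if it has at most $D$ elements, and {\it large} otherwise. We will evaluate $\Psi(T)$ only for $|T|\le2D$, so sides with more than $2D$ elements never occur. The first lemma says that large sides contribute little inside a well spread random set.

\begin{lemma}\label{l:large}
Suppose that $\sum_S\theta^{q|S|}\|\Psi_S\|^{2q}\le1$. Let $0<\delta\le1$, and let $I$ be a random subset of $V$ with
\begin{equation}\label{eq:spread}
\Pr(S\subseteq I)\le\delta^4\theta^{q|S|}\qquad\mbox{whenever }D<|S|\le2D.
\end{equation}
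Then, with probability at least $2/3$, every $T\subseteq I$ with $|T|\le2D$ satisfies
\[
\Bigl\|\sum_{S\subseteq T,\ |S|>D}\Psi_S\Bigr\|\le\sqrt3\cdot4^D\delta.
\]
\end{lemma}

\pf Consider the sum of $\|\Psi_S\|^{2q}$ over all $S\subseteq I$ with $D<|S|\le2D$. Its expectation is at most $\delta^4$, so it is at most $3\delta^4$ with probability at least $2/3$. In that event, each of these pieces has norm at most $(3\delta^4)^{1/2q}\le\sqrt3\,\delta$. The set $T$ has at most $4^D$ subsets. \done

The second lemma says that small sides alone must leave an error, however their pieces are chosen.

\begin{lemma}\label{l:small}
Let $|I|=k$, and let $\psi_S$ be matrices of a common shape, indexed by the sets $S\subseteq I$ with $|S|\le D$. For $T\subseteq I$, put
\[
g(T)=\Bigl\|\sum_{S\subseteq T,\ |S|\le D}\psi_S\Bigr\|_F^2,\qquad
\lambda(T)=\frac12-\rho-(1-\rho)\frac{|T|}{k}.
\]
Then $|g(T)-\lambda(T)|\ge1/(2M)$ for some $T\subseteq I$ with $|T|\le2D$.
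\end{lemma}

\pf Expanding the square, we can write $g(T)-\lambda(T)=\sum_{S\subseteq T}c_S$ for all $T\subseteq I$, where $c_S=0$ for $|S|>2D$. Let $m$ be the maximum of $|g(T)-\lambda(T)|$ over $|T|\le2D$. M\"obius inversion gives $|c_S|\le4^Dm$ for $|S|\le2D$. Since $g(I)\ge0$ and $\lambda(I)=-1/2$, we get
\[
\frac12\le g(I)-\lambda(I)\le4^Dm\sum_{s\le2D}\binom ks\le Mm.
\]
This is the required bound on $m$. \done

\section{A theorem on factorizations of slack matrices}\label{s:crit}
The two estimates combine into a lower bound that does not refer to a graph. We keep the parameters $\rho,q,\theta,D,k$ and $M$ from the last two sections.

\begin{theorem}\label{t:crit}
Let $\I$ be a nonempty family of $k$-subsets of $V$, let $\W$ be a family of subsets of $V$, and let $0<\delta\le1$. Assume the following.
\begin{description}
\item[(i)] A uniformly chosen $I\in\I$ satisfies (\ref{eq:spread}).
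\item[(ii)] $\Pr(U\cup T\notin\W)\le1/(4M)$ for every $T\subseteq V$ with $|T|\le2D$.
\end{description}
Suppose that psd matrices $A_I$ and $B_W$ of order $r$ satisfy
\begin{equation}\label{eq:slack}
\tr(A_IB_W)=\frac12-\frac{|I\cap W|}{k}\qquad\mbox{for all }I\in\I,\ W\in\W.
\end{equation}
Then $r\ge\delta^{-2}M^{-6}$.
\end{theorem}

\pf We first normalize the factors. Let $\bar A$ be the average of the matrices $A_I$. Its range contains the range of each $A_I$. Replace $A_I$ by $\bar A^{-1/2}A_I\bar A^{-1/2}$ and $B_W$ by $\bar A^{1/2}B_W\bar A^{1/2}$, where the inverse is the pseudoinverse. This preserves (\ref{eq:slack}). The average of $\tr A_I$ is now at most $r$. Also, $\tr B_W$ is now the average of (\ref{eq:slack}) over $I$, so it is at most $1/2$.

Apply Lemma \ref{l:expand} with $B(W)=B_W$ for $W\in\W$ and $B(W)=0$ otherwise. The right side of (\ref{eq:mass}) is at most one, and the pieces do not depend on $I$. By Markov's inequality, $\tr A_I\le3r$ with probability at least $2/3$. So we can fix $I\in\I$ for which both this bound and the conclusion of Lemma \ref{l:large} hold. Put $\psi_S=A_I^{1/2}\Psi_S$, and define $g$ and $\lambda$ as in Lemma \ref{l:small}.

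Let $T\subseteq I$ with $|T|\le2D$. By (\ref{eq:square}) and (\ref{eq:slack}),
\[
\|A_I^{1/2}\Psi(T)\|_F^2=\E\left[\left(\frac12-\frac{|I\cap(U\cup T)|}{k}\right){\bf 1}_{U\cup T\in\W}\right].
\]
This quantity is at most $1/2$. Without the indicator the expectation would equal $\lambda(T)$, so by (ii) it differs from $\lambda(T)$ by at most $1/(4M)$.

Since $\|A_I^{1/2}\|_F\le\sqrt{3r}$, deleting the pieces with large sides changes $A_I^{1/2}\Psi(T)$ by a matrix of Frobenius norm at most
\[
\epsilon=3\cdot4^D\delta\sqrt r.
\]
It follows that $|g(T)-\lambda(T)|\le1/(4M)+2\epsilon+\epsilon^2$ for every such $T$. Lemma \ref{l:small} now forces $2\epsilon+\epsilon^2\ge1/(4M)$, and hence $\epsilon\ge1/(12M)$. Finally, $M\ge(2e)^{2D}$ implies $36\cdot4^D\le M^2$. Therefore $\sqrt r\ge\delta^{-1}M^{-3}$. \done

\section{A small approximate formulation}\label{s:lp}
Splitting each stable set into $K$ parts and listing all possible parts saves a factor of about $K$ in the exponent. To save a second factor, we list only the images of the parts under hash functions. This is in the spirit of color-coding \cite{ayz}, which was applied to extended formulations in \cite{kpt}. Collisions are controlled by an edge penalty like the one in \cite{bfp}.

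\begin{lemma}\label{l:lp}
Let $G$ be any graph on $n$ vertices. Let $j$ be a positive integer, let $\Delta\ge1$, and let $H\ge3\Delta^2j$ be a power of two. There is a polytope $P\subseteq\mathbb R_+^V$ with a linear formulation of size at most $20(n+H)^4\binom{H+j}{j}$ that has the following properties.
\begin{description}
\item[(a)] $P$ contains the incidence vector of every stable set of size at most $j$, and $x(V)\le j$ for all $x\in P$.
\item[(b)] Suppose every nonempty subgraph of $G[W]$ has a vertex of degree at most $\Delta-1$. Then $\sum_{u\in W}w_ux_u\le2\alpha_w$ for all $x\in P$ and $w\in\mathbb R_+^V$.
\end{description}
\end{lemma}

\pf Let ${\cal F}$ be a family of at most $16(n+H)^4$ maps $h\colon V\to[H]$ such that a uniformly chosen member has independent uniform values at any four vertices. For example, take the polynomials of degree at most three over the smallest field of characteristic two with at least $\max\{n,H\}$ elements, followed by a linear surjection onto $\mathbb F_2^{\log_2H}$. Let ${\cal M}$ be the set of vectors $m\in\mathbb Z_+^H$ with coordinate sum at most $j$, so that $|{\cal M}|=\binom{H+j}{j}$.

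We use nonnegative variables $X_{uv}=X_{vu}$ for $u,v\in V$ and $\mu_{h,m}$ for $h\in{\cal F}$, $m\in{\cal M}$. Write $x_u=X_{uu}$. We require $X_{uv}=0$ for every edge $uv$, and
\[
x_u\le1,\qquad \sum_vX_{uv}\le jx_u\quad(u\in V),\qquad x(V)\le j.
\]
For all $h\in{\cal F}$ and $s,t\in[H]$, we also require $\sum_m\mu_{h,m}=1$ and
\[
\sum_m\mu_{h,m}m_s=\sum_{h(a)=s}x_a,\qquad
\sum_m\mu_{h,m}m_sm_t=\sum_{h(a)=s,\ h(b)=t}X_{ab}.
\]
Let $P$ be the set of feasible vectors $x$. After adding $2n+1$ slack variables, we have a formulation of the stated size. If $x$ is the incidence vector of a stable set $I$ with $|I|\le j$, take $X=xx^{\top}$ and concentrate $\mu_{h,\cdot}$ on the vector with entries $m_s=|I\cap h^{-1}(s)|$. This proves (a).

For (b), repeatedly remove a vertex of minimum degree from $G[W]$. This orients the edges with all out-degrees at most $\Delta-1$. It also gives a proper coloring with at most $\Delta$ colors, so $w(W)\le\Delta\alpha_w$. Every $z\in\mathbb Z_+^W$ satisfies
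\begin{equation}\label{eq:penalty}
\sum_{u\in W}w_u\Bigl(z_u-z_u(z_u-1)-\sum_{v\colon u\to v}z_uz_v\Bigr)\le\alpha_w.
\end{equation}
Indeed, the bracket is positive only if $z_u=1$ and $z$ vanishes on the out-neighbors of $u$. It then equals one, and these vertices $u$ form a stable set.

Fix a feasible point. Choose $h$ uniformly, then choose $m$ with probabilities $\mu_{h,m}$, and put $z_u=m_{h(u)}$. The constraints give $\E z_u\ge x_u$ and
\begin{align*}
\E\,z_u(z_u-1)&=\sum_{a\ne b}X_{ab}\,\Pr\bigl(h(a)=h(b)=h(u)\bigr),\\
\E\,z_uz_v&=\sum_{a,b}X_{ab}\,\Pr\bigl(h(a)=h(u),\ h(b)=h(v)\bigr).
\end{align*}
In the first sum, the probability is $1/H$ if $u\in\{a,b\}$ and $1/H^2$ otherwise. In the second, let $uv$ be an edge, so that the terms with $\{a,b\}=\{u,v\}$ vanish. In the remaining terms, the probability is $1/H$ if $a=u$ or $b=v$, and $1/H^2$ otherwise.

Each row of $X$ has sum at most $j$, and all entries together have sum at most $j^2$. Both expectations are therefore at most $2j/H+j^2/H^2\le\Delta^{-2}$. Taking expectations in (\ref{eq:penalty}), we obtain
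\[
\sum_{u\in W}w_ux_u\le\alpha_w+\Delta\cdot\Delta^{-2}\,w(W)\le2\alpha_w,
\]
which is (b). \done

\section{Proofs of Theorems \ref{t:half} and \ref{t:main}}\label{s:proof}
Any set containing $\STAB(G)$ has dimension $n$. Hence, for every graph and every $K\ge1$,
\begin{equation}\label{eq:dim}
\sxc_K(G)\ge\sqrt n.
\end{equation}

\noindent
{\bf Proof of Theorem \ref{t:main}:} Fix a graph $G$ that satisfies the conclusions of Lemmas \ref{l:count}, \ref{l:spread} and \ref{l:density}, and let $1\le K\le10^{-5}L/\log L$. This range contains $K=1$ because $d_0$ is large.

\medskip\noindent
{\it The lower bound.} Put $\gamma=1/(50K)$ and $b=d^\gamma$. Then $\gamma L\ge2000\log L$, so $b\ge L^{2000}$ and $\gamma\kappa\ge2000/p$. We choose
\[
k=\Bigl\lfloor\frac{\kappa}{10}\Bigr\rfloor,\quad a=\lceil\gamma\kappa\rceil,\quad D=\Bigl\lfloor\frac{\gamma\kappa}{64}\Bigr\rfloor,\quad
\rho=\frac{b^{1/4}}{d},\quad q=1+\frac\gamma8,\quad\delta=b^{-D/80}.
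\]
These numbers satisfy
\[
D\ge\frac{\gamma\kappa}{100}\ge\frac1p,\qquad 64D\le a\le\frac{k}{4K},\qquad M\le\Bigl(\frac{10e}{\gamma}\Bigr)^{2D}\le L^{2D}.
\]
Let $\I$ be the family of stable sets of size $k$. Let $\W$ be the family of sets $W$ with $\alpha(G[W])\le k/(2K)$. We check the hypotheses of Theorem \ref{t:crit}.

For (i), we have $\theta=\gamma\rho/32\ge\rho/L$ and $\rho^{q-1}\ge d^{-\gamma/8}=b^{-1/8}$. Thus $\theta^q\ge b^{1/8}/(L^2d)$. If $D<|S|\le2D$, then $e^{2p|S|}\le e^{4pD}\le b^{1/16}$, and Lemma \ref{l:spread} gives
\[
\frac{\Pr(S\subseteq I)}{\theta^{q|S|}}\le\bigl(L^3b^{-1/16}\bigr)^{|S|}\le b^{-|S|/20}\le\delta^4.
\]
For (ii), let $|T|\le2D$. If $U$ contains no stable set of size $a$, then $\alpha(G[U\cup T])\le a+2D\le k/(2K)$. Hence Lemma \ref{l:count} gives
\[
\Pr(U\cup T\notin\W)\le\bigl(\rho\,de^{-pa/2}\bigr)^a\le b^{-a/4}\le b^{-16D}\le\frac1{4M}.
\]

Now suppose that $\STAB(G)\subseteq Q\subseteq K\cdot\STAB(G)$ and that $Q$ has a semidefinite formulation of size $r$. For $W\in\W$ and $x\in Q$, we have $x(W)\le K\alpha(G[W])\le k/2$. Lemma \ref{l:fact}, applied to the functions $1/2-x(W)/k$, gives a factorization (\ref{eq:slack}) of order at most $r+1$. By Theorem \ref{t:crit},
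\[
r+1\ge b^{D/40}L^{-12D}\ge b^{D/80}.
\]
Therefore
\[
\log(r+1)\ge\frac{\gamma^2\kappa L}{8000}=\frac{L^2}{2\cdot10^7\,pK^2}.
\]
Together with (\ref{eq:dim}), this proves the lower bound.

\medskip\noindent
{\it The upper bound.} If $K<14$, then (\ref{eq:trivial}) and Lemma \ref{l:count} give $\log\xc_K(G)\le2L^2/p$, which is enough. Otherwise put
\[
J=\lfloor K/14\rfloor,\qquad j=\lceil2\kappa/J\rceil\le3\kappa/J,
\]
and now let $b=d^{1/J}$. Again $b\ge L^{2000}$. Take $P$ from Lemma \ref{l:lp}, with $\Delta=b^2$ and with $H$ the power of two satisfying $3b^4j\le H<6b^4j$. Let $Q=J\cdot P$.

Since $\alpha(G)\le2\kappa$, every stable set is a disjoint union of $J$ stable sets of size at most $j$. By convexity, $\STAB(G)\subseteq Q$.

For the other inclusion, let $x\in P$ and $w\in\mathbb R_+^V$. Let $W$ consist of the $\min\{n,\lceil100\kappa b\rceil\}$ vertices of largest weight. By Lemma \ref{l:density}(a), every nonempty subgraph of $G[W]$ has a vertex of degree at most $800Lb+4+4L\le\Delta-1$. So the vertices of $W$ contribute at most $2\alpha_w$ to $\sum_uw_ux_u$.

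If $W\ne V$, then $W$ contains a stable set of size at least $\kappa/(4J)$ by Lemma \ref{l:density}(b). Every vertex outside $W$ then has weight at most $4J\alpha_w/\kappa$. Since $x(V)\le3\kappa/J$, these vertices contribute at most $12\alpha_w$.

Thus $\sum_uw_ux_u\le14\alpha_w$ for all $w\ge0$. Since $x\ge0$ and subsets of stable sets are stable, this means that $x\in14\cdot\STAB(G)$. Hence $Q\subseteq K\cdot\STAB(G)$.

Finally, $H=n^{O(1)}$ and $\binom{H+j}{j}\le(7eb^4)^j\le b^{5j}$. Therefore
\[
\log\xc_K(G)\le O(\log n)+\frac{15L^2}{pJ^2}.
\]
Since $J\ge K/28$, the upper bound follows. For $K=1$ the term $\log n$ can be dropped, because $L^2/p\ge\log n$. \done

\noindent
{\bf Proof of Theorem \ref{t:half}:} Take $p=1/2$ and $K_0=10^{-5}L/\log L$. For $K\le K_0$, the assertion is Theorem \ref{t:main}. For $K>K_0$, we have $K^{-2}\log n=o(1)$ and
\[
\sqrt n\le\sxc_K(G)\le\xc_K(G)\le\xc_{K_0}(G)=n^{O(1)},
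\]
so the assertion holds there too. \done

\section{Problems and remarks}\label{s:open}
The lower bound uses only the inequalities $x(W)\le K\alpha(G[W])$. It therefore applies to programs that only have to estimate the independence numbers of induced subgraphs, which is the setting of \cite{bfp}. For large constant $d$ it gives $\sxc(G)=2^{\Theta(n)}$. The point here is that the graph is random. In view of \cite{oai,kl}, we claim no priority for the mere existence of graphs with this property.

For constant $d<1$, asymptotically almost surely each component of $G(n,d/n)$ has $O(\log n)$ vertices, so $\xc(G)$ is polynomial. Our proof needs $d$ to be large, but we expect the change to occur as soon as the giant component appears.

\medskip\noindent
{\bf Conjecture 1:} For every constant $d>1$, asymptotically almost surely $G\in G(n,d/n)$ satisfies $\sxc(G)=2^{\Theta(n)}$.

\medskip
Some restriction on $K$ is necessary in Theorem \ref{t:main}. By Lemma \ref{l:density}(a), any $\lceil2\kappa\rceil$ vertices can be properly colored with at most $21L$ colors. Hence the polytope defined by $0\le x_v\le1$ and $x(V)\le2\kappa$ achieves $K=21\log d$ with size $O(n)$.

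\medskip\noindent
{\bf Problem 1:} For sparse random graphs, determine $\xc_K(G)$ and $\sxc_K(G)$ when the order of $K$ lies between $\log d/\log\log d$ and $\log d$.

\medskip
We have made no attempt to optimize $c$ and $C$. For $G\in G(n,1/2)$, the bound (\ref{eq:trivial}) gives $\log_2\xc(G)\le(\frac12+o(1))\log_2^2n$.

\medskip\noindent
{\bf Problem 2:} For $G\in G(n,1/2)$, do $\log_2\xc(G)/\log_2^2n$ and $\log_2\sxc(G)/\log_2^2n$ converge in probability? If so, are the two limits equal?

\end{document}
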